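\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\KK}{\mathcal{K}}

\title{An Undecidable Slicing Problem for Knots in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Milnor's invariants and their analogues, such as Kuzbary's Dwyer number, give computable concordance information about knots in $\#^{\ell}S^1\times S^2$. We prove that no computable invariants can settle the slicing problem for these knots. For each fixed $\ell\geq 19$, there is no algorithm which decides whether a knot in $\#^{\ell}S^1\times S^2$ bounds a locally flat disk in $\natural^{\ell}D^2\times S^2$. This remains true for null-homotopic knots with infinite Dwyer number. The proof turns a system of equations over the group of a ribbon disk into a knot, with one unknown for each summand $D^2\times S^2$. For one explicit ribbon disk, the resulting knots encode Hilbert's tenth problem.
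\end{abstract}

\maketitle

\section{Introduction}

A knot in the boundary of a $4$-manifold $X$ is \emph{slice in $X$} if it bounds a properly embedded disk there. In this paper disks are locally flat, so we work in the topological category, where Milnor's invariants are concordance invariants. After $B^4$, the simplest simply connected setting for this problem is
\[
X_\ell=\natural^{\ell}D^2\times S^2,\qquad Y_\ell=\partial X_\ell=\#^{\ell}S^1\times S^2 .
\]
The intersection form of $X_\ell$ is zero, and $X_\ell$ embeds in $S^4$.

Davis, Nagel, Park, and Ray showed in \cite{DNPR} that the knots which are slice in $X_1$ fill out infinitely many concordance classes. In \cite{Kuz}, Kuzbary extended the first non-vanishing Milnor invariant to a concordance invariant $D(K)$ of null-homologous knots in $Y_\ell$, the Dwyer number, and used it to distinguish knots which are slice in $X_\ell$. Stees has since defined Milnor's invariants in all closed orientable $3$-manifolds \cite{Ste}, and Cavallo and Stipsicz have found null-homologous knots which are not smoothly slice in $X_1$ and $X_2$ \cite{CS}. Two questions lie behind work of this kind.

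\begin{itemize}
\item \textit{Can some collection of computable invariants tell us exactly which knots are slice in $X_\ell$?}
\item \textit{How much of the slicing problem is left when the higher order linking data of a knot is trivial?}
\end{itemize}

We show that for large $\ell$ the answer to the first question is no, and that what is left in the second contains every Diophantine problem. Write $\N=\{0,1,2,\dots\}$. A knot in $Y_\ell$ is given to an algorithm as a diagram, drawn together with a standard $0$-framed unlink of $\ell$ components.

\begin{thm}\label{thm:main}
Fix $\nu\geq 1$ and $\ell\geq 2\nu+1$. There is an algorithm which assigns to each polynomial $P\in\Z[n_1,\dots,n_\nu]$ a null-homotopic knot $K_P\subset Y_\ell$ with $D(K_P)=\infty$ such that the following are equivalent.
\begin{enumerate}
\item $P$ has a zero in $\N^\nu$.
\item $K_P$ is slice in $X_\ell$.
\item $K_P$ is slice in some compact oriented topological $4$-manifold $X$ with $\partial X=Y_\ell$ for which $H_2(Y_\ell;\Q)\to H_2(X;\Q)$ is onto.
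\end{enumerate}
\end{thm}

Hilbert's tenth problem over $\N$ is unsolvable with nine unknowns \cite{Jon}, and this gives our main conclusion.

\begin{thm}\label{thm:undecidable}
Fix $\ell\geq 19$. There is no algorithm which decides whether a knot in $\#^{\ell}S^1\times S^2$ is slice in $\natural^{\ell}D^2\times S^2$, even if the knot is known to be null-homotopic and to have infinite Dwyer number. Moreover, the set of knots which are not slice in $\natural^{\ell}D^2\times S^2$ is not recursively enumerable.
\end{thm}

The last sentence says that every effectively listed family of computable slice obstructions, finite or infinite, misses some knot which is not slice. By contrast, the Dwyer number is computable. Kuzbary identifies it with the weight of the first non-vanishing Milnor invariant of a link in $S^3$, and Ionin, Ivanov, Kuzminskiy, and Mikhailov recently showed that one can decide whether all Milnor invariants of a link vanish \cite[Theorem F]{IIKM}.

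The proof also locates the difficulty. The \emph{degrees} of a slice disk in $X_\ell$ are its algebraic intersection numbers with the cocores of the $\ell$ two-handles.

\begin{prop}\label{prop:degrees}
Fix $\ell\geq19$. There is no computable function $g$ such that every knot which is slice in $X_\ell$ and has a diagram with $N$ crossings bounds a slice disk with all degrees at most $g(N)$ in absolute value.
\end{prop}

The classical undecidability theorems in topology come from the word problem in a fundamental group. Here $X_\ell$ is simply connected, and we use equations over a group instead. We show that each summand $D^2\times S^2$ behaves like an unknown, whose value is chosen by the slice disk. The terms in the following statement are defined in Section \ref{sec:derived}. Roughly, a derived solution is a solution in a tower of solvable groups into which the higher order Alexander modules of $A$ inject.

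\begin{thm}\label{thm:equations}
Let $A$ be the group of a ribbon disk in $B^4$, and fix $\ell$. There is an algorithm which assigns to each admissible system $\Sigma$ of equations over $A$ in $\ell$ unknowns a null-homotopic knot $K(\Sigma)\subset Y_\ell$ with $D(K(\Sigma))=\infty$ such that:
\begin{enumerate}
\item if $\Sigma$ has a solution in $A$, then $K(\Sigma)$ is slice in $X_\ell$;
\item if $K(\Sigma)$ is slice in a $4$-manifold $X$ as in Theorem \ref{thm:main}(3), then $\Sigma$ has a derived solution.
\end{enumerate}
\end{thm}

We then exhibit one ribbon group, and a class of systems over it, for which a derived solution forces a true one. This class is large enough to encode every polynomial.

Whether sliceness in $B^4$ can be decided is a well-known open problem; see \cite{Man}. The closest published result we know is the theorem of de Mesmay, Rieck, Sedgwick, and Tancer that computing the $4$-ball Euler characteristic of a link is NP-hard \cite{dMRST}. We do not settle the case of $B^4$. Nor do we settle the smooth version of Theorem \ref{thm:undecidable}, since the disks in Theorem \ref{thm:equations}(1) come from a topological theorem of Cochran, Friedl, and Teichner \cite{CFT}.

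Several ingredients are due to others. The obstruction uses the von Neumann signatures of Cochran, Orr, and Teichner \cite{COT1,COT2}, and the idea of Cochran and Teichner \cite{CT} of infecting by a knot whose signature exceeds the Cheeger--Gromov bound. Lemma \ref{lem:inject} is a duality argument for the unlocalized Blanchfield forms of Cochran, Harvey, and Leidy \cite{CHL}, and its conclusion resembles the injectivity theorem of Cochran and Harvey \cite{CH}. Infection of a ribbon link is also used in \cite[Theorem G]{IIKM} to constrain every group in a homology cobordism class. On the algebraic side, the undecidability of addition together with multiplication by powers of $2$ is due to Pheidas \cite{Phe} and to B\"uchi and Senger \cite{BS}. Ganardi and Lohrey transferred it to exponent equations in the Baumslag--Solitar group $BS(1,2)$; see \cite[Theorem E.1]{BGZ}. Gray and Levine \cite{GL} showed that equations over the Baumslag--Gersten group can define a cyclic subgroup, and used this to encode arithmetic. Section \ref{sec:arithmetic} follows the same line, but it has to control solutions in the quotients of an unknown group.

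\subsection{Future Questions}
\begin{enumerate}
\item Is smooth sliceness in $X_\ell$ undecidable for some $\ell$? Our obstruction applies to smooth disks, so only the construction of disks is missing.
\item What is the least $\ell$ for which Theorem \ref{thm:undecidable} holds?
\item Is concordance of knots in $Y_\ell\times I$ decidable?
\end{enumerate}

\subsection{Outline}
Section \ref{sec:background} collects the results we quote. Section \ref{sec:derived} builds the knots $K(\Sigma)$ and proves Theorem \ref{thm:equations}. Section \ref{sec:arithmetic} carries out arithmetic in a particular ribbon group and deduces the other results above.

\section{Background}\label{sec:background}

We write $[g,h]=ghg^{-1}h^{-1}$. The exterior of a knot $K$ in its ambient $3$-manifold is $E_K$.

View $X_\ell$ as $B^4$ with $0$-framed $2$-handles attached along an unlink $U$. Let $\gamma=\gamma_1\cup\dots\cup\gamma_\ell\subset Y_\ell$ be the framed link of belt circles. Turning the handles upside down gives
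\begin{equation}\label{eq:upsidedown}
X_\ell=(Y_\ell\times I)\cup(\text{$2$-handles along }\gamma)\cup B^4 .
\end{equation}
There are disjoint spheres $S_1,\dots,S_\ell\subset Y_\ell$ such that $S_i$ meets $\gamma$ in one point, which lies on $\gamma_i$. Cutting $Y_\ell$ along them gives $S^3$ with $2\ell$ balls removed.

\begin{definition}[Kuzbary \cite{Kuz}]
Let $K\subset Y_\ell$ be null-homologous. Consider homomorphisms from the free group of rank $\ell+1$ to $\pi_1(E_K)$ which induce an isomorphism on $H_1$. The \emph{Dwyer number} $D(K)$ is the supremum of those $m$ for which one of them induces an isomorphism modulo the $m^{th}$ terms of the lower central series.
\end{definition}

The lower central series will not see our knots, so we use the \emph{rational derived series}
\[
G^{(0)}=G,\qquad G^{(n+1)}=\ker\big(G^{(n)}\to H_1(G^{(n)};\Q)\big).
\]
Each quotient $G/G^{(n)}$ is poly-(torsion-free abelian), or PTFA. For a PTFA group $\Gamma$, the ring $\Q\Gamma$ is an Ore domain. We write $\KK$ for its skew field of fractions, which is flat over $\Q\Gamma$; see \cite[Section 2]{COT1}. Twisted chain complexes are complexes of left modules.

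\begin{lem}[Strebel \cite{Str}]\label{lem:strebel}
Let $\Gamma$ be PTFA. A square matrix over $\Q\Gamma$ whose augmentation is invertible over $\Q$ is invertible over $\KK$. Consequently, if $C_*$ is a complex of finitely generated free $\Q\Gamma$-modules and $H_i(\Q\otimes_{\Q\Gamma}C_*)=0$, then $H_i(\KK\otimes_{\Q\Gamma}C_*)=0$.
\end{lem}

The second statement follows from the first, since the rank of each differential over $\KK$ is at least the rank of its augmentation.

A closed oriented $3$-manifold $M$ with a homomorphism $\varphi\colon\pi_1(M)\to\Gamma$ has a von Neumann $\rho$-invariant $\rho(M,\varphi)\in\mathbb{R}$. If $(M,\varphi)$ bounds a compact oriented topological $4$-manifold $V$ over $\Gamma$, then $\rho(M,\varphi)$ is the difference between the $L^2$-signature and the ordinary signature of $V$; see \cite[Section 5]{COT1} and \cite{CW}. This gives the first part of the following theorem. The second part is due to Cheeger and Gromov \cite{CG}.

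\begin{thm}\label{thm:rho}
Let $M$ be a closed oriented $3$-manifold.
\begin{enumerate}
\item Suppose $(M,\varphi)$ bounds $V$ over a PTFA group $\Gamma$. If $H_2(M)\to H_2(V)$ is onto with coefficients in $\Q$ and with coefficients in $\KK$, then $\rho(M,\varphi)=0$.
\item There is a constant $C_M$ such that $|\rho(M,\varphi)|\leq C_M$ for all $\Gamma$ and $\varphi$.
\end{enumerate}
\end{thm}

Let $L\subset S^3$ be a link, let $\eta=\eta_1\cup\dots\cup\eta_N$ be a trivial link disjoint from $L$, and let $J\subset S^3$ be a knot. Replace a tubular neighborhood of each $\eta_j$ by a copy of $E_J$, matching the meridian of $J$ with the longitude of $\eta_j$ and the longitude of $J$ with the meridian of $\eta_j$. The result is again $S^3$, and the image $L(\eta,J)$ of $L$ is the \emph{infection} of $L$ by $J$ along $\eta$. Concretely, the strands passing through a spanning disk for each $\eta_j$ are tied into the knot $J$.

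There is a degree one map from $E_J$ to the solid torus which is a homeomorphism on the boundary, an isomorphism on integral homology, and the abelianization on $\pi_1$. Extending it by the identity gives degree one maps $f$ from the exterior and the $0$-surgery of $L(\eta,J)$ to those of $L$. The kernel of $f_*$ on $\pi_1$ is normally generated by the commutator subgroups of the copies of $\pi_1(E_J)$. Let $\rho_0(J)$ be the average of the Levine--Tristram signature of $J$ over the circle. It is additive under connected sum and equals $\pm4/3$ for a trefoil.

\begin{lem}[{\cite[Proposition 3.2]{COT2}, \cite[Lemma 2.3]{CHL}}]\label{lem:additive}
Let $M$ and $M'$ be the $0$-surgeries on $L$ and $L(\eta,J)$, and let $\varphi\colon\pi_1(M)\to\Gamma$ with $\Gamma$ PTFA. Then
\[
\rho(M',\varphi\circ f_*)=\rho(M,\varphi)+\#\{j\mid\varphi(\eta_j)\neq1\}\cdot\rho_0(J).
\]
\end{lem}

\begin{thm}[Cochran--Friedl--Teichner \cite{CFT}]\label{thm:cft}
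Let $R\subset S^3$ be a knot with a slice disk $\Delta\subset B^4$. Let $\eta$ be a trivial link in $S^3$, disjoint from $R$, whose components are null-homotopic in $B^4\setminus\Delta$. Then $R(\eta,J)$ is topologically slice for every knot $J$.
\end{thm}

This is the case of \cite[Theorem 1.5]{CFT} in which the infecting string link is a split union of knots, so that all of its Milnor invariants vanish.

Next let $\Delta\subset B^4$ be a ribbon disk with boundary $R$ and exterior $W$, and let $A=\pi_1(W)$. Then $\partial W$ is the $0$-surgery $M_R$, and $\pi_1(M_R)\to A$ is onto. The group $A$ has a presentation
\begin{equation}\label{eq:ribbon}
\langle\, t,t_1,\dots,t_k\mid t_j=u_j\,t\,u_j^{-1},\ 1\leq j\leq k\,\rangle ,
\end{equation}
where $t$ is a meridian and the $u_j$ are words in all the generators. Conversely, every such presentation comes from a ribbon disk: fuse an unlink with meridians $t,t_1,\dots,t_k$ along $k$ bands whose cores spell the $u_j$. See, for example, \cite{How}.

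Finally, we need Matiyasevich's nine unknowns theorem.

\begin{thm}[See Jones \cite{Jon}]\label{thm:nine}
For every recursively enumerable set $S$ of positive integers there is a polynomial $P(s,n_1,\dots,n_9)$ with integer coefficients such that a positive integer $s$ lies in $S$ if and only if $P(s,\cdot)$ has a zero in $\N^9$.
\end{thm}

\section{Slicing data in the derived series}\label{sec:derived}

Throughout this section, fix $\ell$ and a ribbon disk $\Delta$, with $R$, $W$, $A$ and $t$ as above. Let $F$ be the free group on $x_1,\dots,x_\ell$.

\begin{definition}
A \emph{system of equations over $A$} is a finite set $\Sigma\subset A*F$. It is \emph{admissible} if it lies in the kernel of the projection $A*F\to F$. A \emph{solution in $A$} is a homomorphism $A*F\to A$ which is the identity on $A$ and kills $\Sigma$.
\end{definition}

Given a group $G$, put
\[
\Gamma_n=G/G^{(n)},\qquad \Lambda_n=\Q\Gamma_n,\qquad L_n=G^{(n)}/G^{(n+1)} .
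\]
The group $L_n$ is torsion-free abelian, and $\Gamma_n$ acts on it by conjugation. By Shapiro's lemma,
\[
H_1(G;\Lambda_n)=H_1(\Gamma_{n+1};\Lambda_n)=L_n\otimes\Q .
\]

\begin{definition}\label{def:derived}
A \emph{derived solution} of $\Sigma$ consists of a group $G$ and homomorphisms $\psi_n\colon A*F\to\Gamma_n$ for $n\geq1$, compatible with the projections $\Gamma_{n+1}\to\Gamma_n$, such that:
\begin{enumerate}
\item each $\psi_n$ kills $\Sigma$;
\item $\psi_1(t)\neq1$;
\item for each $n\geq 1$, the $\Lambda_n$-linear map $\iota_n\colon H_1(A;\Lambda_n)\to L_n\otimes\Q$ induced by $\psi_{n+1}$ is injective.
\end{enumerate}
\end{definition}

Here the coefficients on $A$ are given by $\psi_n$. An element $g\in A$ with $\psi_n(g)=1$ has a class $[g]\in H_1(A;\Lambda_n)$, and $\iota_n[g]=\psi_{n+1}(g)$.

We now build the knot of an admissible system $\Sigma$. Place $R$ in a ball in $Y_\ell$ which misses $\gamma$ and the spheres $S_i$. From now on $E_R$ is the exterior of $R$ in $Y_\ell$, and $M=M_R\,\#\,Y_\ell$ is the $0$-surgery on $R$ in $Y_\ell$. Then
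\[
\pi_1(E_R)=\pi_1(S^3\setminus R)*F,
\]
where $x_i$ is represented by $\gamma_i$, based by a path missing the spheres. Fix once and for all a connected sum $J$ of right-handed trefoils with $|\rho_0(J)|>C_M$. It does not depend on $\Sigma$.

Since $A$ is finitely presented, the kernel of $\pi_1(S^3\setminus R)\to A$ has a finite set of normal generators, which we also fix. Let $v_1,\dots,v_N\in\pi_1(E_R)$ consist of these normal generators together with one lift of each element of $\Sigma$. Every $v_j$ dies in $\pi_1(Y_\ell)=F$, so it is a product of conjugates of $t^{\pm1}$.

Begin with a trivial link of $N$ components in a small ball. For each factor in the product for $v_j$, push a finger of the $j^{th}$ component across $R$, along an arc which misses $\gamma$ and spells the conjugating element. We obtain a link $\eta\subset E_R$ such that $\eta_j$ represents the conjugacy class of $v_j$. If we forget $R$, the finger moves are isotopies, so $\eta$ bounds disjoint disks in $Y_\ell\setminus\gamma=S^3\setminus U$.

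\begin{definition}
Let $Y^J$ be the result of replacing a neighborhood of each $\eta_j$ in $Y_\ell$ by $E_J$. The spanning disks give a diffeomorphism $Y^J\cong Y_\ell$ which is the identity near $\gamma$. The knot $K(\Sigma)\subset Y_\ell$ is the image of $R\subset Y^J$.
\end{definition}

Equivalently, $K(\Sigma)\cup U$ is the infection of the split link $R\sqcup U$ by $J$ along $\eta$. Each step can be carried out on a diagram, so $\Sigma\mapsto K(\Sigma)$ is algorithmic. For the rest of the section write $K=K(\Sigma)$, and let $M_K$ be its $0$-surgery.

We have degree one maps $f\colon E_K\to E_R$ and $f\colon M_K\to M$. By the Mayer--Vietoris sequence they induce isomorphisms on integral homology. They also induce isomorphisms on homology with coefficients in $\Q\Gamma$ for any homomorphism $\pi_1(M)\to\Gamma$ which kills all the $\eta_j$, since the coefficients are then constant on each copy of $E_J$.

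\begin{prop}\label{prop:dwyer}
The knot $K$ is null-homotopic and $D(K)=\infty$.
\end{prop}

\begin{proof}
Infection changes $R$ only inside disjoint balls, so $K$ is homotopic to $R$, which lies in a ball. The composite
\[
\pi_1(E_K)\xrightarrow{f_*}\pi_1(S^3\setminus R)*F\longrightarrow\Z*F
\]
is an isomorphism on $H_1$, and it is onto on $H_2$ because the target is free. By Stallings' theorem \cite{Sta} it is an isomorphism on every lower central series quotient. It is surjective, and any section has the same property. Hence $D(K)=\infty$.
\end{proof}

The next proposition explains why the summands of $X_\ell$ act as unknowns. The attaching circles in \eqref{eq:upsidedown} may be passed through the knot at will, and doing so assigns values to the $x_i$.

\begin{prop}\label{prop:slice}
If $\Sigma$ has a solution in $A$, then $K$ is slice in $X_\ell$.
\end{prop}

\begin{proof}
Lift the image of $x_i$ under the solution to $g_i\in\pi_1(S^3\setminus R)$. Write $g_i^{-1}$ as a product of conjugates of $t^{\pm1}$ in this group. Push fingers of $\gamma_i$ across $R$ accordingly, along disjoint arcs which miss the spheres and a neighborhood of $\eta$. We obtain a framed link $\gamma'$ such that:
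\begin{itemize}
\item $\gamma'$ is isotopic to $\gamma$ in the exterior of $\eta$ in $Y_\ell$;
\item $\gamma'$ meets the spheres exactly as $\gamma$ does;
\item $\gamma'_i$ represents the conjugacy class of $x_ig_i^{-1}$ in $\pi_1(E_R)$.
\end{itemize}

Let $Y'$ be the result of surgery on $Y_\ell$ along $\gamma'$. A regular neighborhood $N_i$ of $S_i\cup\gamma_i'$ is a punctured $S^1\times S^2$ which misses $R$, and the surgery turns it into a ball. The complement of the $N_i$ is the original $S^3$ with $\ell$ balls removed. Each of these balls consists of two of the original $2\ell$ balls joined by a thickened arc, and misses $R$. Hence $(Y',R)\cong(S^3,R)$.

The meridian and the longitude of $\gamma_i'$ lie in $N_i$, so they are null-homotopic in $Y'\setminus R$. The inclusion of $E_R\setminus\gamma'$ in $Y'\setminus R$ therefore induces a homomorphism
\[
\pi_1(S^3\setminus R)*F\longrightarrow\pi_1(Y'\setminus R)=\pi_1(S^3\setminus R)
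\]
which is the identity on the first factor and sends $x_i$ to $g_i$. The image of each $v_j$ dies in $A$. Thus each $\eta_j\subset Y'=S^3$ is null-homotopic in $B^4\setminus\Delta$. By the first property of $\gamma'$, the link $\eta$ bounds disjoint disks missing $\gamma'$, so it is a trivial link in $Y'$ with the same longitudes as before. By Theorem \ref{thm:cft}, the infection $K'$ of $R\subset Y'$ by $J$ along $\eta$ is slice in $B^4$.

The isotopy from $\gamma$ to $\gamma'$ also takes place in $Y^J$. By \eqref{eq:upsidedown},
\[
X_\ell\cong(Y^J\times I)\cup(\text{$2$-handles along }\gamma')\cup B^4 ,
\]
by a diffeomorphism extending the given identification of $Y_\ell$ with $Y^J$. Surgery along $\gamma'$ and infection along $\eta$ have disjoint supports, so the product annulus $R\times I\subset Y^J\times I$ runs from $K$ to $K'\subset\partial B^4$. Cap it off with a slice disk for $K'$.
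\end{proof}

For the converse direction, suppose that $K$ bounds a locally flat disk in a compact oriented $4$-manifold $X$ with $\partial X=Y_\ell$, and that $H_2(Y_\ell;\Q)\to H_2(X;\Q)$ is onto. We may assume $X$ is connected. The disk has a normal bundle \cite[Section 9.3]{FQ}. Let $V$ be its exterior, and let $G=\pi_1(V)$. As a compact manifold, $V$ has the homotopy type of a finite complex.

\begin{lem}\label{lem:exterior}
We have $\partial V=M_K$, and the meridian of $K$ is nonzero in $H_1(V;\Q)$. Let $\varphi\colon G\to\Gamma$ be a homomorphism to a PTFA group whose restriction to $\pi_1(M_K)$ factors through $f_*$. Then $H_2(M_K)\to H_2(V)$ is onto with coefficients in $\Q$ and in $\KK$.
\end{lem}

\begin{proof}
The intersection form of $X$ is zero, so the disk induces the Seifert framing on $K$, and $\partial V=M_K$. With rational coefficients there is an exact sequence
\[
0\to H_2(V)\to H_2(X)\to\Q\to H_1(V).
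\]
The middle map is intersection with the disk, and the last map sends $1$ to the meridian. Every class in $H_2(X)$ comes from $Y_\ell$, where $K$ is null-homologous, so the middle map is zero. Thus the meridian is nonzero and $H_2(V;\Q)=H_2(X;\Q)$. Since $H_2(E_K)\to H_2(Y_\ell)$ is onto, so is $H_2(E_K;\Q)\to H_2(V;\Q)$.

The spheres $S_i$ span $H_2(E_R;\Q)$, and they lift to classes in $H_2(E_R;\Q\Gamma)$. A degree one map is onto on twisted homology, so these classes lift further to $\sigma_1,\dots,\sigma_\ell\in H_2(E_K;\Q\Gamma)$. As $f$ is a rational homology equivalence, the images of the $\sigma_i$ span $H_2(E_K;\Q)$, and hence $H_2(V;\Q)$.

Adjoin $\ell$ free generators in degree $3$ to the chain complex $C_*(V;\Q\Gamma)$, with boundaries representing the $\sigma_i$. The new complex has no second homology over $\Q$. By Lemma \ref{lem:strebel} it has none over $\KK$, so the $\sigma_i$ span $H_2(V;\KK)$.
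\end{proof}

\begin{lem}\label{lem:die}
Each of the $N$ copies of $\pi_1(E_J)$ maps into $G^{(n)}$ for every $n$.
\end{lem}

\begin{proof}
This is clear for $n=0$. Assume it for $n$. Each copy then has abelian image in $\Gamma_{n+1}$, so $\pi_1(M_K)\to\Gamma_{n+1}$ has the form $\varphi\circ f_*$ for some $\varphi\colon\pi_1(M)\to\Gamma_{n+1}$. By Lemma \ref{lem:exterior}, Theorem \ref{thm:rho}(1), and Lemma \ref{lem:additive},
\[
0=\rho(M,\varphi)+\#\{j\mid\varphi(\eta_j)\neq1\}\cdot\rho_0(J).
\]
Since $|\rho_0(J)|>C_M$, we have $\varphi(\eta_j)=1$ for all $j$. Hence each copy of $\pi_1(E_J)$ has trivial image in $\Gamma_{n+1}$.
\end{proof}

It follows that each map $\pi_1(M_K)\to\Gamma_n$ factors through $\pi_1(M)=\pi_1(M_R)*F$ and kills every $v_j$. By the choice of the $v_j$, we obtain compatible homomorphisms
\[
\psi_n\colon A*F\to\Gamma_n
\]
which kill $\Sigma$. Lemma \ref{lem:exterior} gives $\psi_1(t)\neq1$. So the relations of $A$ are forced to hold in each $\Gamma_n$. Duality now prevents any further collapse.

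\begin{lem}\label{lem:inject}
For each $n\geq1$, the map $\iota_n\colon H_1(A;\Lambda_n)\to L_n\otimes\Q=H_1(V;\Lambda_n)$ is injective.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda_n$, with skew field of fractions $\KK$. Let $\beta$ denote the Bockstein homomorphism of $0\to\Lambda\to\KK\to\KK/\Lambda\to0$. Since $\psi_n(t)\neq1$, a circle representing $t$ has no first homology over $\Lambda$ or $\KK$. We will use three facts.

\smallskip
(a) \emph{Every nonzero element of $H_1(A;\Lambda)$ pairs nontrivially with a class in $H^1(A;\KK/\Lambda)$.}
Let $Z$ be the $2$-complex of the presentation \eqref{eq:ribbon}, and let $Z_0\subset Z$ be the circle $t$. Then $H_1(A;\Lambda)=H_1(Z;\Lambda)$ injects into $H_1(Z,Z_0;\Lambda)=\Lambda^k/\Lambda^kB$, where $B$ is the matrix of Fox derivatives of the relators with respect to $t_1,\dots,t_k$. The augmentation of $B$ is the identity, so $B$ is invertible over $\KK$ by Lemma \ref{lem:strebel}. The map $v\mapsto vB^{-1}$ embeds $\Lambda^k/\Lambda^kB$ in $(\KK/\Lambda)^k$. Its coordinates are cocycles on $(Z,Z_0)$, and they give the required classes.

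\smallskip
(b) \emph{The module $H_1(M_R;\Lambda)$ is torsion.}
The first homology of $M_R$ relative to a meridian vanishes over $\Q$, and hence over $\KK$. Therefore $H_1(M_R;\KK)=0$.

\smallskip
(c) \emph{For a compact oriented $4$-manifold $V'$ over $\Gamma_n$, a class in $H^2(\partial V';\Lambda)$ extends over $V'$ if and only if its Poincar\'e dual dies in $H_1(V';\Lambda)$.}
This is Poincar\'e--Lefschetz duality applied to the exact sequences of the pair.

\smallskip
Let $i\colon H_1(M_R;\Lambda)\to H_1(W;\Lambda)=H_1(A;\Lambda)$ be induced by inclusion. It is onto because $\pi_1(M_R)\to A$ is onto. Let $M_R^\circ\subset M$ be the punctured summand, and let $e$ be the composite
\[
H_1(M_R;\Lambda)=H_1(M_R^\circ;\Lambda)\longrightarrow H_1(M;\Lambda)\xrightarrow{\ f_*^{-1}\ }H_1(M_K;\Lambda).
\]
Here $f_*$ is invertible because the $\eta_j$ die in $\Gamma_n$. All the fundamental groups involved map compatibly to $\Gamma_{n+1}$. Hence
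\begin{equation}\label{eq:natural}
\text{the image of $e(z)$ in $H_1(V;\Lambda)$ is $\iota_n(i(z))$, for every $z\in H_1(M_R;\Lambda)$.}
\end{equation}

Suppose that $\iota_n(i(\alpha))=0$, and let $\theta\in H^1(W;\KK/\Lambda)=H^1(A;\KK/\Lambda)$. By (a) it suffices to show that $\theta(i(\alpha))=0$.

Let $z\in H_1(M_R;\Lambda)$ be the Poincar\'e dual of $\beta(\theta|_{M_R})$. By (c) applied to $W$, we have $i(z)=0$. The class $\theta|_{M_R}$ vanishes on the ball $M_R\setminus M_R^\circ$, so it comes from $H^1(M_R^\circ,\partial M_R^\circ;\KK/\Lambda)$. Extend this relative class by zero over $M$, and pull it back by $f$ to get $\theta_K\in H^1(M_K;\KK/\Lambda)$. By construction,
\[
\theta_K(e(\alpha))=\theta(i(\alpha)).
\]
Since $f$ has degree one, the Poincar\'e dual of $\beta\theta_K$ is $e(z)$. By \eqref{eq:natural} this dies in $H_1(V;\Lambda)$. By (c), $\beta\theta_K$ is the restriction of a class $\xi\in H^2(V;\Lambda)$.

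The image of $\xi$ in $H^2(V;\KK)$ restricts to zero on $M_K$, because $\xi|_{M_K}$ is a Bockstein. Dualizing Lemma \ref{lem:exterior} over the skew field $\KK$ shows that $H^2(V;\KK)\to H^2(M_K;\KK)$ is injective. So $\xi$ dies in $H^2(V;\KK)$, and $\xi=\beta\theta_V$ for some $\theta_V\in H^1(V;\KK/\Lambda)$.

Now $\theta_K-\theta_V|_{M_K}$ has zero Bockstein, so it comes from $H^1(M_K;\KK)$. Such a class vanishes on torsion elements of $H_1(M_K;\Lambda)$, and $e(\alpha)$ is torsion by (b). Using \eqref{eq:natural} once more, we conclude that
\[
\theta(i(\alpha))=\theta_K(e(\alpha))=\theta_V\big(\iota_n(i(\alpha))\big)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equations}]
The knot $K(\Sigma)$ is null-homotopic and has infinite Dwyer number by Proposition \ref{prop:dwyer}. Part (1) is Proposition \ref{prop:slice}. For part (2), Lemmas \ref{lem:exterior}, \ref{lem:die}, and \ref{lem:inject} show that $G=\pi_1(V)$ and the maps $\psi_n$ form a derived solution.
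\end{proof}

\section{Arithmetic in the group of a ribbon disk}\label{sec:arithmetic}

From now on we work with the group
\[
A=\langle\, t,a,b,h\mid tat^{-1}=a^2,\quad aba^{-1}=b^2,\quad bhb=hbh\,\rangle ,
\]
and we put $c=(bh)^3b^{-6}$. Numbers will be stored as powers of $a$, and the first relation multiplies them by powers of $2$. The other two relations let a single equation say that an element is a non-negative power of $a$.

\begin{lem}\label{lem:isribbon}
The group $A$ is the group of a ribbon disk with meridian $t$.
\end{lem}

\begin{proof}
The three relations can be rewritten as
\[
a=t\,(ata^{-1})^{-1},\qquad b=a\,(bab^{-1})^{-1},\qquad h=(bh)\,b\,(bh)^{-1}.
\]
Introduce generators $t_j=u_jtu_j^{-1}$ for $1\leq j\leq7$, where
\[
(u_1,\dots,u_7)=(a,\ b,\ ba,\ bh,\ bha,\ bhb,\ bhba).
\]
Each of the three relations is equivalent, given the earlier ones, to the corresponding relation in the list
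\[
a=t\,t_1^{-1},\qquad b=t\,t_1^{-1}t_3\,t_2^{-1},\qquad h=t_4\,t_5^{-1}t_7\,t_6^{-1}.
\]
Eliminating $a$, $b$ and $h$ leaves a presentation of the form \eqref{eq:ribbon}.
\end{proof}

In the next two lemmas we fix a derived solution of some system over $A$. We use the same letter for an element of $A$ and its image in $\Gamma_n$ when no confusion can arise.

\begin{lem}\label{lem:modules}
The following hold.
\begin{enumerate}
\item $\psi_1(a)=1$, and $1\mapsto\psi_2(a)$ defines an embedding of $\Lambda_1/\Lambda_1(t-2)$ in $L_1\otimes\Q$.
\item $\psi_2(b)=1$, and $1\mapsto\psi_3(b)$ defines an embedding of $\Lambda_2/\Lambda_2(a-2)$ in $L_2\otimes\Q$.
\item $\psi_4(c)=1$, and $1\mapsto\psi_5(c)$ defines an embedding of $\Q[\Gamma_4/\langle b\rangle]$ in $L_4\otimes\Q$.
\end{enumerate}
In particular, $a$ has infinite order in $\Gamma_2$.
\end{lem}

\begin{proof}
Let $Z=Z_1\cup Z_2\cup Z_3$ be the $2$-complex of the defining presentation of $A$, where $Z_i$ consists of the $i^{th}$ relator and the two generators occurring in it. We first check that $H_1(Z_i;\Lambda_n)\to H_1(Z;\Lambda_n)$ is injective in each of the following cases:
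\[
i=1;\qquad i=2\text{ and }\psi_n(a)\neq1;\qquad i=3\text{ and }\psi_n(b)\neq1 .
\]
The pairs $(Z,Z_1)$ and $(Z,Z_1\cup Z_2)$ are rationally acyclic, so their second homology over $\KK$ vanishes by Lemma \ref{lem:strebel}. Their second homology over $\Lambda_n$ is a submodule of a free module, so it vanishes too. Thus the first homology groups of $Z_1$ and of $Z_1\cup Z_2$ inject into that of $Z$. Next, $Z_2$ meets $Z_1$ in the circle $a$, and $Z_3$ meets $Z_1\cup Z_2$ in the circle $b$. A circle which is nontrivial in $\Gamma_n$ has no first homology over $\Lambda_n$, so the other two cases follow from the Mayer--Vietoris sequence. By Definition \ref{def:derived}(3), $H_1(Z_i;\Lambda_n)$ embeds in $L_n\otimes\Q$ in all three cases.

Consider the complex of $\langle u,v\mid uvu^{-1}v^{-2}\rangle$, with a homomorphism to $\Gamma_n$ which kills $v$ but not $u$. Its $1$-cycles over $\Lambda_n$ are the multiples of the edge $v$, and the boundary of its $2$-cell is $(u-2)$ times that edge. So its first homology is generated by $[v]$ and equals
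\begin{equation}\label{eq:cosets}
\Lambda_n/\Lambda_n(u-2)=\bigoplus_{g\langle u\rangle\in\Gamma_n/\langle u\rangle}\Q\cdot g[v],
\qquad\text{where }u[v]=2[v].
\end{equation}
Every summand is nonzero, because $u$ has infinite order in $\Gamma_n$.

Since $a=[t,a]$, we have $\psi_1(a)=1$. Applying \eqref{eq:cosets} to $Z_1$ gives (1), and hence $\psi_2(a)\neq1$. Since $b=[a,b]$, both $\psi_2(a)$ and $\psi_2(b)$ lie in the abelian group $L_1$, and so $\psi_2(b)=1$. Applying \eqref{eq:cosets} to $Z_2$ gives (2), and hence $\psi_3(b)\neq1$.

Let $T=\pi_1(Z_3)$. This is the trefoil group, with meridian $b$ and longitude $c$. Write $T'$, $T''$, $T'''$ for the terms of its ordinary derived series. The trefoil is fibered of genus one, so $T'$ is the fundamental group of a punctured torus whose boundary is $c$. Therefore $T'/T''\cong\Z^2$, and $T''/T'''$ is the free $\Z[T'/T'']$-module on $c$. As $T/T''=(T'/T'')\rtimes\langle b\rangle$ and $b$ commutes with $c$, this says that
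\begin{equation}\label{eq:trefoil}
T''/T'''\cong\Z\big[(T/T'')/\langle b\rangle\big],\qquad\text{generated by }c .
\end{equation}

The group $T$ is normally generated by $b$, so its image in $\Gamma_3$ lies in $L_2$. This image is abelian, torsion-free, and nontrivial. Thus the kernel of $T\to\Gamma_3$ is $T'$, and
\[
H_1(Z_3;\Lambda_3)=\Lambda_3\otimes_{\Z[T/T']}T'/T'' .
\]
This module contains $T'/T''$ and embeds in $L_3\otimes\Q$. Hence the kernel of $T\to\Gamma_4$ is exactly $T''$. In particular $\psi_4(c)=1$, and by \eqref{eq:trefoil},
\[
H_1(Z_3;\Lambda_4)=\Lambda_4\otimes_{\Z[T/T'']}T''/T'''=\Q[\Gamma_4/\langle b\rangle],
\]
generated by $[c]$. This module embeds in $L_4\otimes\Q$, which proves (3).
\end{proof}

For $y\in A*F$, define
\[
\tau(y)=[\,yby^{-1},\,c\,]\in A*F .
\]
This element dies in $F$, so any finite set of such elements is an admissible system. The next lemma is the reason for our choice of $A$. We know very little about the group $G$, and $\Gamma_2$ may well contain roots of $a$. Even so, the equation $\tau(y)=1$ admits only non-negative integer powers of $a$.

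\begin{lem}\label{lem:test}
Let $y\in A*F$.
\begin{enumerate}
\item A homomorphism $A*F\to A$ which is the identity on $A$ and sends $y$ to $a^n$, with $n\in\N$, kills $\tau(y)$.
\item If $\psi_5(\tau(y))=1$, then $\psi_2(y)=a^n$ for a unique $n\in\N$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $a^nba^{-n}=b^{2^n}$, which commutes with $c$.

For (2), the hypothesis says that $\psi_4(yby^{-1})$ fixes $\psi_5(c)\in L_4$. By Lemma \ref{lem:modules}(3), the stabilizer of this element in $\Gamma_4$ is $\langle b\rangle$. So $\psi_4(yby^{-1})=b^m$ for some integer $m$. Project this equality to $\Gamma_3$ and use Lemma \ref{lem:modules}(2) to get
\[
\psi_2(y)\cdot[b]=m[b]\quad\text{in }\Lambda_2/\Lambda_2(a-2).
\]
In the decomposition \eqref{eq:cosets}, the left side is a nonzero element of the summand indexed by $\psi_2(y)\langle a\rangle$. The right side lies in the summand indexed by $\langle a\rangle$. Hence $\psi_2(y)=a^n$ for some $n\in\Z$, and $2^n=m$. Since $m$ is an integer, $n\geq0$. The exponent is unique because $a$ has infinite order in $\Gamma_2$.
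\end{proof}

Each unknown $x_i$ will carry two numbers $p_i$ and $m_i$, which are read off from the words
\[
\alpha_i=x_i\,a\,x_i^{-1}\qquad\text{and}\qquad\delta_i=[t,x_i].
\]
Call a polynomial $E\in\Z[p_1,\dots,p_\ell,m_1,\dots,m_\ell]$ \emph{$m$-linear} if its total degree in $m_1,\dots,m_\ell$ is at most one. For $\epsilon\in\N^\ell$, let $x^\epsilon=x_1^{\epsilon_1}\cdots x_\ell^{\epsilon_\ell}$, and define $p^\epsilon$ in the same way. Assign the word $x^\epsilon a(x^\epsilon)^{-1}$ to the monomial $p^\epsilon$, and the word $x^\epsilon\delta_i(x^\epsilon)^{-1}$ to the monomial $p^\epsilon m_i$. For $m$-linear $E$, let $y_E\in A*F$ be the product, in some fixed order, of the words of its monomials raised to the corresponding coefficients. Then in any homomorphic image of $A*F$, and for any integers $p_i$ and $m_i$,
\begin{equation}\label{eq:evaluate}
\alpha_i=a^{p_i}\text{ and }\delta_i=a^{m_i}\text{ for all }i
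\quad\Longrightarrow\quad y_E=a^{E(p,m)} .
\end{equation}

\begin{prop}\label{prop:inequalities}
Let $E_1,\dots,E_s$ be $m$-linear, and let $\Sigma$ consist of all the elements $\tau(\alpha_i)$, $\tau(\delta_i)$, and $\tau(y_{E_j})$.
\begin{enumerate}
\item If the inequalities $E_j(p,m)\geq0$ have a solution with $p_i\in\{1,2,4,8,\dots\}$ and $m_i\in\N$, then $\Sigma$ has a solution in $A$.
\item If $\Sigma$ has a derived solution, then the inequalities have a solution with $p_i,m_i\in\N$ and $\psi_2(\alpha_i)=a^{p_i}$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), write $p_i=2^{d_i}$ and send $x_i$ to $a^{m_i}t^{d_i}$. Then $\alpha_i$ goes to $a^{p_i}$, and $\delta_i$ goes to $ta^{m_i}t^{-1}a^{-m_i}=a^{m_i}$. By \eqref{eq:evaluate} and Lemma \ref{lem:test}(1), this is a solution.

For (2), Lemma \ref{lem:test}(2) gives $p_i,m_i\in\N$ with $\psi_2(\alpha_i)=a^{p_i}$ and $\psi_2(\delta_i)=a^{m_i}$. By \eqref{eq:evaluate}, $\psi_2(y_{E_j})=a^{E_j(p,m)}$. This is a non-negative power of $a$, again by Lemma \ref{lem:test}(2). Since $a$ has infinite order in $\Gamma_2$, we get $E_j(p,m)\geq0$.
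\end{proof}

It remains to express an arbitrary polynomial equation by $m$-linear inequalities, in such a way that the two ranges for the $p_i$ give the same answer. We use the classical congruence $(1+q)^n\equiv1+nq \pmod{q^2}$.

\begin{lem}\label{lem:diophantine}
Let $\ell\geq2\nu+1$. From $P\in\Z[n_1,\dots,n_\nu]$ one can compute finitely many $m$-linear inequalities with the following properties.
\begin{enumerate}
\item If $P$ has a zero in $\N^\nu$, then they have a solution with $p_i\in\{1,2,4,8,\dots\}$ and $m_i\in\N$.
\item If they have a solution with $p_i,m_i\in\N$, then $P$ has a zero in $\{0,\dots,p_1\}^\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
Replacing $P$ by its square, we may assume $P\geq0$. Let $d\geq0$ bound the degree of $P$, and let $H$ be the sum of the absolute values of its coefficients. Rename $p_1,\dots,p_{\nu+1}$ as $u,r_1,\dots,r_\nu$, and rename $m_1,\dots,m_{2\nu+1}$ as $n_1,\dots,n_\nu,k_0,k_1,\dots,k_\nu$. The other variables will not be used. Put
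\[
q=u^{d+H+2}-1 ,
\]
so that $q>Hu^d$ whenever $u\geq2$. Impose the following conditions, for $1\leq i\leq\nu$:
\begin{gather}
u\geq2,\qquad n_i\leq u,\qquad r_i-1=q\,n_i+q^2k_i,\label{eq:first}\\
q^d\,P\Big(\frac{r_1-1}{q},\dots,\frac{r_\nu-1}{q}\Big)=q^{d+1}k_0.\label{eq:second}
\end{gather}
The left side of \eqref{eq:second} is a polynomial in $u$ and the $r_i$ with integer coefficients. So all the conditions are $m$-linear, and each equality is a pair of inequalities.

For (1), let $n$ be a zero of $P$. Let $u\geq2$ be a power of $2$ which is at least every $n_i$. Put $r_i=(1+q)^{n_i}$, which is also a power of $2$. The binomial theorem provides $k_i\in\N$ satisfying \eqref{eq:first}. The number $P(n_1+qk_1,\dots,n_\nu+qk_\nu)$ is non-negative and congruent to $P(n)=0$ modulo $q$. It therefore equals $qk_0$ for some $k_0\in\N$, which gives \eqref{eq:second}.

For (2), the conditions imply that $P(n_1+qk_1,\dots,n_\nu+qk_\nu)=qk_0$. So $q$ divides $P(n)$. But $0\leq P(n)\leq Hu^d<q$, and hence $P(n)=0$.
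\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Given $P$, form the inequalities of Lemma \ref{lem:diophantine} and then the admissible system $\Sigma$ of Proposition \ref{prop:inequalities}. By Lemma \ref{lem:isribbon}, Theorem \ref{thm:equations} applies to $A$. Let $K_P=K(\Sigma)$. This knot is null-homotopic and has $D(K_P)=\infty$.

If $P$ has a zero in $\N^\nu$, then $\Sigma$ has a solution in $A$, by Lemma \ref{lem:diophantine}(1) and Proposition \ref{prop:inequalities}(1). So $K_P$ is slice in $X_\ell$, and (1) implies (2). Since $H_2(Y_\ell)\to H_2(X_\ell)$ is an isomorphism, (2) implies (3). If (3) holds, then $\Sigma$ has a derived solution by Theorem \ref{thm:equations}(2). Proposition \ref{prop:inequalities}(2) and Lemma \ref{lem:diophantine}(2) then give a zero of $P$ in $\N^\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
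Let $S$ be a recursively enumerable set of positive integers which is not recursive, and let $P$ be as in Theorem \ref{thm:nine}. Apply Theorem \ref{thm:main} with $\nu=9$ to the polynomials $P(s,\cdot)$. We obtain a computable sequence of null-homotopic knots $K_s\subset Y_\ell$ with $D(K_s)=\infty$, such that $K_s$ is slice in $X_\ell$ if and only if $s\in S$. An algorithm for sliceness would decide membership in $S$. An enumeration of the knots which are not slice would enumerate the complement of $S$. Both are impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:degrees}]
Let $K_s$ be as in the previous proof, and suppose it bounds a slice disk in $X_\ell$ with exterior $V$. Then $\Gamma_1=H_1(V)$ is infinite cyclic and generated by $t$. The curve $\gamma_1$ bounds the cocore of the first $2$-handle. So $\psi_1(x_1)=t^{d_1}$, where $d_1$ is, up to sign, the first degree of the disk.

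By Lemma \ref{lem:modules}(1), conjugation by $x_1$ multiplies the nonzero element $\psi_2(a)\in L_1\otimes\Q$ by $2^{d_1}$. The solution in Proposition \ref{prop:inequalities}(2) therefore has $p_1=2^{d_1}$. By Lemma \ref{lem:diophantine}(2), $P(s,\cdot)$ has a zero with all coordinates at most $2^{|d_1|}$. A computable function $g$ as in the statement would thus reduce membership in $S$ to a finite search, which is impossible.
\end{proof}

\end{document}
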